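\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\F}{\mathcal F}
\newcommand{\Oo}{\mathcal O}

\title{Non-product $s$--cobordisms with free fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $5$--dimensional topological $s$--cobordism theorem fails for the free group of rank two, and for every finitely presented group that maps onto it. More generally, each Boolean formula gives a family of smoothly $s$--cobordant compact $4$--manifolds whose homeomorphism types correspond to the connected components of its set of solutions. It follows that homeomorphism rel boundary is PSPACE--hard to decide, even for $4$--manifolds homotopy equivalent to a wedge of two circles.
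\end{abstract}

Two theorems borrowed from high dimensions underlie the classification of topological $4$--manifolds: surgery, which produces manifolds, and the $5$--dimensional $s$--cobordism theorem, which produces homeomorphisms. Both follow from the disk embedding theorem, so they hold when the fundamental group is \emph{good} \cite{FQ}. Groups of subexponential growth are good \cite{FT,KQ}. The proof in \cite{KQ} is based on the grope splitting of \cite{K}, and it has been extended to further amenable groups in \cite{K2}. The test case for the general problem has always been the free group, since a neighborhood of a capped grope has free fundamental group. The recent preprint \cite{O1} shows that the free group $F_2$ of rank two is not good. This removes the known method of proof, but it does not decide whether $s$--cobordisms with fundamental group $F_2$ are products.

This paper shows that they need not be. The examples come from explicit links, and they are distinguished by an obstruction computed from presentations of $3$--manifold groups in characteristic three. The same obstruction classifies a large family of manifolds within one $s$--cobordism class.

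All $s$--cobordisms are compact and are products along the boundary. Two manifolds with the same boundary are homeomorphic \emph{rel boundary} if the identity of the boundary extends to a homeomorphism. A \emph{$1$--handlebody} is a boundary connected sum of copies of $S^1\times D^3$. We often use the theorem of Laudenbach--Po\'enaru \cite{LP} that two $1$--handlebodies with the same boundary are diffeomorphic rel boundary. Commutators are $[x,y]=xyx^{-1}y^{-1}$.

\begin{thm}[Failure of the $s$--cobordism theorem]\label{main}
Let $\pi$ be a finitely presented group which maps onto $F_2$. There are compact smooth orientable $4$--manifolds with fundamental group $\pi$ which are smoothly $s$--cobordant but not homeomorphic. If $\pi$ is free, they can be chosen homotopy equivalent to a wedge of circles.
\end{thm}

In particular, among finitely generated free groups, closed orientable surface groups and right-angled Artin groups, the topological $s$--cobordism theorem holds exactly for the abelian ones.

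Here is an outline of the proof. Take a Kirby diagram in which the $2$--handles come in plumbed pairs. Putting a dot on one member of each pair gives a filling of a fixed $3$--manifold, provided that the dotted circles are unlinked. Commutators in the diagram forbid certain combinations of dots. The main step, Lemma \ref{marking}, says that any topological filling with suitable homology obeys the same rules. Now a homeomorphism between two fillings lets us cut out of an infinite cyclic cover a compact manifold which looks like the first filling on the left and like the second on the right. Somewhere in between, a dot has to move from one member of a pair to the other, and the diagram is designed to forbid this.

The rules may be prescribed at will. Call two satisfying assignments of a Boolean formula \emph{connected} if one can pass from the first to the second through satisfying assignments, changing one variable at a time.

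\begin{thm}[Boolean formulas]\label{boolean}
Let $\pi$ be as in Theorem \ref{main}, and let $\varphi$ be a formula in conjunctive normal form. There are compact smooth orientable $4$--manifolds $M_\alpha$ with fundamental group $\pi$, indexed by the satisfying assignments $\alpha$ of $\varphi$, such that:
\begin{enumerate}
\item[\rm(a)] any two of them are smoothly $s$--cobordant;
\item[\rm(b)] if $\alpha$ and $\alpha'$ are connected, then $M_\alpha$ and $M_{\alpha'}$ are diffeomorphic;
\item[\rm(c)] otherwise they are not homeomorphic.
\end{enumerate}
If $\pi$ is free, the $M_\alpha$ can be chosen homotopy equivalent to a wedge of circles.
\end{thm}

The formula $\bigwedge_{i\le n}(p_i\Leftrightarrow p_i')$ gives $2^n$ homeomorphism types in one $s$--cobordism class. The theorem also limits what a classification over the free group could look like.

\begin{cor}\label{pspace}
The following problem is PSPACE--hard. Given two Kirby diagrams which differ by exchanging some dots and zeros, and which describe $s$--cobordant manifolds homotopy equivalent to $S^1\vee S^1$, decide whether these manifolds are homeomorphic rel boundary.
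\end{cor}

For $S^1$ in place of $S^1\vee S^1$ the answer is always yes. All our examples have nonempty boundary, and the obstruction uses it. We do not know whether the $s$--cobordism theorem fails for \emph{closed} manifolds with free fundamental group, or for all groups containing $F_2$.

Before turning to the proofs we compare them with earlier work. The preprint \cite{O2} constructs homotopy equivalent, non-homeomorphic closed aspherical $4$--manifolds with a word-hyperbolic fundamental group. Together with \cite{BL} and surgery in dimension five, this shows that the $s$--cobordism theorem fails for that group. One may expect to extract from it an example with a free group of some unspecified rank. But unlike goodness, the $s$--cobordism theorem is not known to pass to subgroups or quotients, so this does not settle the question for a prescribed group such as $F_2$ or a surface group.

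Our obstruction owes several ideas to \cite{O1}: the model with plumbed pairs and conjugated commutators, cutting along walls with torus boundary, deforming a representation, and truncating by Frobenius to get a finite complex. The argument there passes through Chern--Simons potentials, algebraic approximation and reduction to positive characteristic, and it ends in a nonexistence statement. Here these steps are replaced by Lemma \ref{wall}, a consequence of Poincar\'e duality for a single wall. It makes a choice between the two sides of each wall, in the spirit of the $A$--$B$ slice program \cite{FL}, and such choices can be compared for two fillings. No result of \cite{O1,O2} is assumed. Exchanges of dots and zeros with standard doubles come from the theory of corks \cite{CFHS,M}, and the use of the region between two walls in a cyclic cover goes back at least to \cite{S}.

\begin{proof}[Proof of Theorem \ref{main}]
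We first build examples for a free group of larger rank and distinguish them rel boundary. The group is changed, and the condition on the boundary removed, at the end. The construction is given in the generality needed for Theorem \ref{boolean}.

Fix a nonempty finite set of \emph{edges}. Each edge $e$ has two \emph{ends} $e^+,e^-$, and $\bar h$ denotes the end opposite to $h$. Fix a family $\F$ of nonempty sets of ends. For Theorem \ref{main} it is enough to take one edge $e$ and $\F=\{\{e^+,e^-\}\}$.

Now add one more edge $t$, and call the sets $c_0\cup\{t^+\}$ and $c_0\cup\{t^-\}$, for $c_0\in\F$, \emph{clauses}. A set of ends is \emph{admissible} if it contains no clause. A \emph{state} is an admissible set containing exactly one end of each edge. The following sets are admissible: any set with at most one element, any set containing no end of $t$, and $s\cup\{t^+,t^-\}$ for any state $s$.

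We form a pure braid with one strand for each end, and with further \emph{plain} strands: $f$, $g$, and one strand $z_c$ for each clause $c$. The meridian of a strand $j$ is $\mu_j$, and we abbreviate $\mu_f,\mu_g$ to $f,g$. For a clause $c=\{h_1,\dots,h_n\}$ put
\[
w_c=[\dots[[f,\nu_{h_1}],\nu_{h_2}],\dots,\nu_{h_n}],\qquad \nu_h=\mu_h\,g\mu_hg^{-1}.
\]
The braid is the product, over all clauses, of the braids in which $z_c$ travels along the loop $w_c$ while the other strands stay fixed. Let $L\subset S^3$ be its closure and $E$ the exterior of $L$, with boundary tori $T_j$. The zero-framed longitudes $\lambda_j$ are words in the meridians, compatible with deleting strands. We base $\mu_j$ and $\lambda_j$ along a common path. Since $w_c$ becomes trivial when any one $\mu_{h_i}$ is set to $1$, we have:
\begin{enumerate}
\item[(L1)] If $S$ is admissible, then $S$ and the plain strands form a trivial braid.
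\item[(L2)] Deleting all the $z_c$ leaves an unlink, in whose group the curve $z_c$ represents the conjugacy class of $w_c$.
\end{enumerate}

For an admissible set $S$, let $N_S$ be the $1$--handlebody obtained from $D^4$ by removing standard disks bounded by the plain components and those in $S$. Its boundary is the union of $E$ and solid tori $V_j$. The curve that bounds a disk in $V_j$ is $\lambda_j$ if $j$ is plain or belongs to $S$, and it is $\mu_j$ otherwise.

For each edge, identify $T_{e^+}$ with $T_{e^-}$, matching base points, so that
\begin{equation}\label{ab}
a:=\mu_{e^+}=\lambda_{e^-},\qquad b:=\lambda_{e^+}=\mu_{e^-}.
\end{equation}
This identification reverses orientation. If $s$ is a state, it extends to the solid tori $V_{e^\pm}\subset\partial N_s$. Gluing these for all edges gives a smooth oriented $4$--manifold $C_s$. Its boundary $\Sigma$ does not depend on $s$.

Let $\Gamma$ be a wedge of circles, with one circle for each plain strand and a circle $x_e$ for each edge. Let $F=\pi_1\Gamma$ and let $r$ be its rank. By (L1), all longitudes die when the meridians of the ends are set to $1$. So there is a map $q\colon\Sigma\to\Gamma$ which sends each plain meridian to its circle, kills the other meridians, and runs once around $x_e$ on a bicollar of the glued torus of $e$. We take this torus to be the preimage of the midpoint of $x_e$. The map $q$ is onto on $\pi_1$.

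\begin{lemma}[The fillings]\label{fillings}
Let $s$ and $s'$ be states.
\begin{enumerate}
\item[\rm(a)] The map $q$ extends to a homotopy equivalence $q_s\colon C_s\to\Gamma$, for which the preimage of the midpoint of $x_e$ is the glued solid torus of $e$.
\item[\rm(b)] If $s,s'$ differ on one edge and $s\cup s'$ is admissible, then $C_s$ and $C_{s'}$ are diffeomorphic rel boundary.
\item[\rm(c)] $C_s$ and $C_{s'}$ are smoothly $s$--cobordant, and $C_s\cup_\Sigma-C_{s'}\cong\#^rS^1\times S^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Extend $q$ by constants over the solid tori $V_h$, and then over $N_s$. Up to homotopy, $C_s$ is the $2$--complex with generators the plain meridians, the $x_e$, and the $\mu_h$ for $h\in s$. It has one relation for each $h\in s$, equating $\mu_h$ with the conjugate of $\lambda_{\bar h}$ by $x_e^{\pm1}$. For the end $\tau\in s$ of $t$, the word $\lambda_{\bar\tau}$ is trivial by (L1), so this relation cancels the generator $\mu_\tau$. After that, (L1) shows that all the words $\lambda_{\bar h}$ are trivial, and the other relations cancel the other $\mu_h$. What remains is $\Gamma$.

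(b) Let $S$ be admissible, and glue the solid tori of $N_S$ for some of the edges which have exactly one end in $S$. If $S$ remains admissible after adding the opposite ends of these edges, then the result is a $1$--handlebody. Indeed, gluing $V_h$ to $V_{\bar h}$, where $h\in S$, amounts to attaching a $1$--handle and a $2$--handle that follows the two cores. By (L1), this $2$--handle runs once over the $1$--handle of $N_S$ belonging to $h$, and over no other $1$--handle of $N_S$. So the two cancel.

Apply this to $N_s$ and to $N_{s'}$, gluing only the edge on which the states differ. We get two $1$--handlebodies with the same boundary, so they are diffeomorphic rel boundary. The remaining gluings are the same for both.

(c) By (b) we may change the end of $t$ in $s'$, so assume that $s$ and $s'$ differ on $t$. Start with $N_{s\cap s'}$ and glue the solid tori of the edges on which the states agree. By the observation in (b), the result $X_0$ is a $1$--handlebody. For every other edge, attach zero-framed $2$--handles along its two ends and plumb them together once. Call the result $X$. A plumbed pair is a ball $D^2\times D^2$ attached along a neighborhood of a Hopf link, so for one sign of the plumbings $\partial X=\Sigma$.

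For $h\in s\smallsetminus s'$, the cores of the handles and the standard disks form disjoint framed spheres $S_h$. Surgery on them gives $C_s$. To see this, note that removing a neighborhood of $S_h$ removes the disk for $h$ from $D^4$ and reduces $D^2\times D^2$ to a collar on $V_{\bar h}$. The copy of $D^3\times S^1$ which is glued in joins this collar to $V_h$. In the same way, spheres $S_h$ with $h\in s'\smallsetminus s$ give $C_{s'}$.

Attach $3$--handles to $X\times[0,1]$ along the first family of spheres at the bottom and the second at the top. This gives a cobordism $W$ from $C_s$ to $C_{s'}$. Each plumbing contributes a $1$--handle to $X$, and each sphere runs once over its own $2$--handle and over no other. Hence the $3$--handles cancel all the plumbed $2$--handles, and $W$ is $X_0\times[0,1]$ with $1$--handles attached. So $W$ is a boundary connected sum of copies of $S^1\times D^4$.

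Seen from $C_s$, the cobordism consists of $3$--handles and of $2$--handles attached along the null-homotopic circles $\mu_h$. The same is true from $C_{s'}$. Both inclusions are therefore $\pi_1$--isomorphisms of aspherical spaces, and $W$ is an $s$--cobordism because the Whitehead group of $F$ vanishes \cite{St}. Finally, $C_s\cup_\Sigma-C_{s'}=\partial W$.
\end{proof}

We now set these manifolds aside to develop the obstruction. Let $k$ be an algebraically closed field of characteristic $3$, and let $\g=\mathfrak{gl}_2(k)$. Choose a basis $v_1,\dots,v_4$ of $\g$, orthonormal for the form $\operatorname{tr}(xy)$, with $v_1$ a multiple of $\operatorname{diag}(1,-1)$. Define $\rho\colon F\to GL_2(k)$ by
\[
\rho(f)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \rho(g)=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
and by sending the other generators to $1$. It acts on $\g$ by conjugation.

A \emph{network} is a closed $3$--manifold assembled from finitely many copies of $E$ as follows. The plain tori are filled along their longitudes. Some tori $T_{e^+}$ are glued by \eqref{ab} to a torus $T_{e^-}$, in the same copy of $E$ or in another one. Every remaining torus $T_h$ is filled along $\mu_h$ or along $\lambda_h$. In the second case, the end $h$ of that copy is \emph{marked}. The recipe for $q$ maps a network to $\Gamma$, so it carries the local system $\rho$.

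\begin{lemma}[Marking]\label{marking}
Let $K$ be a compact connected oriented topological $4$--manifold whose boundary is a network. Suppose that $\rho$ extends over $K$, and that $H_2(K;\g)=H_3(K;\g)=0$. Suppose also that the gluing tori bound disjoint connected bicollared $3$--manifolds in $K$, called walls, on which $\rho$ is trivial. Then one can mark one of the two ends at each gluing so that, in every copy of $E$, the set of marked ends is admissible.
\end{lemma}

The proof rests on a property of a single wall. Let $Y$ be a compact connected oriented $3$--manifold whose boundary is a torus $T$ with basis $a,b$. Up to homotopy equivalence, $Y$ is obtained from $T$ by attaching finitely many cells of positive dimension. Assign to $a$ and $b$ the matrices $1+\sum a_iv_i$ and $1+\sum b_iv_i$. Assign to each new $1$--cell the identity plus a matrix of new variables, and call all these variables $u=(u_1,\dots,u_l)$. For each new $2$--cell, evaluate its boundary word and subtract the identity. The entries of these matrices form a vector $\kappa(a,b,u)$ of $m$ power series without constant terms. We write $\kappa,\kappa_{a_i},\kappa_{b_i},\kappa_{u_j}\in k[[u]]^m$ for this vector and its partial derivatives at $a=b=0$.

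Consider the finite-dimensional algebra
\[
A=k[u]/(u_1^3,\dots,u_l^3)\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_m),
\]
graded by the degree in $\theta$. A vector $w\in k[[u]]^m$ defines the operator $\iota(w)=\sum w_j\,\partial/\partial\theta_j$ on $A$. These operators anticommute, and $d=\iota(\kappa)$ is the Koszul differential. In $A\otimes A$ we distinguish the factors by superscripts $\pm$, and put
\[
D_i^+=\iota(\kappa_{a_i})^+,\qquad D_i^-=\iota(\kappa_{b_i})^-,\qquad
\Delta=\prod_{j=1}^l(u_j^+-u_j^-)^2\prod_{j=1}^m(\theta_j^+-\theta_j^-).
\]
In characteristic $3$ we have $(u_j^+-u_j^-)^3=0$, so $\Delta$ is annihilated by $G(u^+)-G(u^-)$ for every power series $G$. Therefore
\begin{equation}\label{diag}
\bigl(\iota(w)^++\iota(w)^-\bigr)\Delta=0\qquad\text{for every }w.
\end{equation}
In particular, $\Delta$ is a cycle.

\begin{lemma}[Walls]\label{wall}
There are cycles $\zeta_i^+,\zeta_i^-\in A\otimes A$ of degree $m$, for $1\le i\le4$, such that $\sum_iD_i^+\zeta_i^+$ and $\sum_iD_i^-\zeta_i^-$ are boundaries and $\Delta$ is homologous to $\zeta_1^++\zeta_1^-$.
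\end{lemma}

\begin{proof}
Over the ring $\Oo=k[[u]]/(\kappa)$, our matrices define a representation of $\pi_1Y$ which is trivial on $T$. Let $C_*$ be the cellular chains of $Y$, and $C^*$ the cellular cochains of $(Y,T)$, with coefficients in the adjoint local system $\g\otimes\Oo$. Thus $C^2=\Oo^m$. By Fox calculus, the vectors $\kappa_{u_j}$ span $\delta C^1$, while $\kappa_{a_i}$ and $\kappa_{b_i}$ represent the images of $a^*\otimes v_i$ and $b^*\otimes v_i$ under $H^1(T)\to H^2(Y,T)$. Poincar\'e duality is a chain equivalence $C_*\to C^{3-*}$. It induces a map from $Q=C_1/\partial C_2$ to $C^2/\delta C^1$ which sends the cycles $bv_i$ and $av_i$ to $\pm\kappa_{a_i}$ and $\pm\kappa_{b_i}$, with signs independent of $i$.

The tensor $\sum v_i\otimes v_i$ is invariant under conjugation. Together with the diagonal map of $Y$, it defines a homomorphism $H_2(Y;\Oo)\to H_2(C_*\otimes_\Oo C_*)$. Taking the component of bidegree $(1,1)$ gives a well-defined homomorphism from the latter group to $Q\otimes_\Oo Q$. The composition sends $[T]$ to
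\[
\pm\sum_i(av_i\otimes bv_i-bv_i\otimes av_i).
\]
But $[T]=0$ in $Y$. Since $2$ is invertible, $\sum av_i\wedge bv_i=0$ in $\bigwedge^2Q$. So $\sum\kappa_{a_i}\wedge\kappa_{b_i}$ vanishes in $\bigwedge^2(C^2/\delta C^1)$. In other words, there are $p_j\in k[[u]]^m$ and $p'_j\in\bigwedge^2k[[u]]^m$ with
\[
\sum_i\kappa_{a_i}\wedge\kappa_{b_i}=\sum_{j=1}^l p_j\wedge\kappa_{u_j}+\sum_{j=1}^m\kappa_j\,p'_j ,
\]
where $\kappa_j$ is the $j$th entry of $\kappa$.

Extend $\iota$ to bivectors by $\iota(w\wedge w')=\iota(w)\iota(w')$. The operators $\partial/\partial u_j$ are well defined on $A$, again because the characteristic is $3$. The anticommutator of $d$ with $\iota(p_j)\,\partial/\partial u_j$ is $\iota(p_j)\iota(\kappa_{u_j})$, and its anticommutator with $\theta_j\,\iota(p'_j)$ is $\kappa_j\,\iota(p'_j)$. Hence $\sum_i\iota(\kappa_{a_i})\iota(\kappa_{b_i})$ is null-homotopic on $A$. By \eqref{diag} it follows that
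\begin{equation}\label{omega}
\sum_{i=1}^4D_i^+D_i^-[\Delta]=0\quad\text{in }H(A\otimes A)=H(A)\otimes H(A).
\end{equation}

Regard $D_i^\pm$ as an operator on its own factor $H(A)$. Let $I^\pm$ be the sum of the images of $D_2^\pm,D_3^\pm,D_4^\pm$, and let $R^\pm$ be the kernel of the map $H(A)\to H(A)/I^\pm$ induced by $D_1^\pm$. By \eqref{omega}, the tensor product of these two maps kills $[\Delta]$. Over a field this means that
\[
[\Delta]\in R^+\otimes H(A)+H(A)\otimes R^-.
\]
Write $[\Delta]=[\zeta_1^+]+[\zeta_1^-]$ accordingly, in degree $m$. The definition of $R^\pm$ supplies the other cycles $\zeta_i^\pm$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{marking}]
All (co)homology of spaces is taken with coefficients in $\g$. Let $K_0$ be $\partial K$ with the open solid tori of the strands $z_c$ removed. We first check that
\[
H^1(K,K_0)=H^2(K,K_0)=0.
\]
The local system is self-dual, so we may use homology. Poincar\'e duality gives $H_1(K,\partial K)=H_2(K,\partial K)=0$. Hence $H_1(K,K_0)=0$, and $H_2(K,K_0)$ is generated by the meridian disks of the removed solid tori. This group injects into $H_1(K_0)$, so it remains to see that the cycles $\lambda_{z_c}\otimes v$ vanish there. In the wedge of meridians, the coordinates of such a cycle are given by the Fox derivatives $\partial\lambda_{z_c}/\partial\mu_j$, evaluated under $\rho$. This value does not change if the meridians of all ends other than $j$ are set to $1$. Doing so makes the word trivial, by (L1).

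Let $Y$ be the union of the walls and $T=\partial Y$. Let $(P,P_0)$ be the pair $(K,K_0)$ cut open along $Y$. It contains two copies $Y^\pm$ of $Y$, bounded by the tori $T_{e^\pm}$. By the Mayer--Vietoris sequence, the difference of the two restriction maps
\begin{equation}\label{MV}
H^j(P,P_0)\longrightarrow H^j(Y,T)\quad\text{is bijective for $j=1$ and injective for $j=2$.}
\end{equation}

Next we deform $\rho$. From now on, ``end'' means an end in a particular copy of $E$. Let $\Lambda$ be the tensor product, over all glued or marked ends $h$, of the algebras
\[
\Lambda_h=k[\xi_{h,1},\dots,\xi_{h,4}]/(\xi_{h,1},\dots,\xi_{h,4})^2.
\]
Put $\xi_h=\sum\xi_{h,i}v_i$ for these ends, and $\xi_h=0$ for the others. On each copy of $E$, send $\mu_h$ to $1+\xi_h$ and keep the values of $\rho$ on the plain meridians. By (L2) this is a representation, and it kills all longitudes except the $\lambda_{z_c}$. So it defines a local system $\rho_\Lambda$ on $P_0$.

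The matrix $\rho_\Lambda(\nu_h)$ is the identity plus twice the diagonal part of $\xi_h$. The commutator of $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ with this matrix is of the same form, with $x$ multiplied by $\xi_{h,1}$ and a nonzero constant. Thus, for a clause $c$ consisting of glued or marked ends,
\begin{equation}\label{word}
\rho_\Lambda(w_c)=\begin{pmatrix}1&\ \mathrm{const}\cdot\prod_{h\in c}\xi_{h,1}\\0&1\end{pmatrix},\qquad \mathrm{const}\in k^\times.
\end{equation}

Consider local systems on $P$, over complete local $\Lambda$--algebras with residue field $k$, which lift $\rho$ and extend $\rho_\Lambda$. Since $P_0$ meets every component of $P$, we may replace $P$ by a complex obtained from $P_0$ by attaching finitely many cells of positive dimension. Such a local system is then an assignment of matrices to the new $1$--cells, subject to the relations given by the new $2$--cells. So there is a universal one, over a ring $R$.

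We use the usual obstruction theory for lifting across a surjection of rings with one-dimensional kernel $k\epsilon$. If the matrices are lifted arbitrarily, the errors in the relations form a $2$--cocycle, whose class in $H^2(P,P_0)$ is the obstruction. When it vanishes, the lifts form a torsor under $H^1(P,P_0)$.

Collect the variables and the equations of all the walls into single vectors $u$ and $\kappa$, and now let $m$ be the total number of equations. Restricting the universal local system to $Y^\pm$ gives vectors $u^\pm$ with entries in $R$. By \eqref{ab}, they are zeros of
\[
\kappa^+=\kappa(\xi_{e^+},0,u^+),\qquad \kappa^-=\kappa(0,\xi_{e^-},u^-).
\]
By injectivity in \eqref{MV} for $j=1$, the entries of $u^+-u^-$ generate the cotangent space of $R$ over $\Lambda$. Hence $R=\Lambda[[y]]/J$ for an ideal $J$, where $y$ is a vector of variables mapping to $u^+-u^-$. Lift $u^+$ to $\Lambda[[y]]$ and set $u^-=u^+-y$. Then $\kappa^\pm$ become vectors with entries in $J$. The products in \eqref{word} also lie in $J$, because $\lambda_{z_c}$ bounds a disk in $P$.

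We claim that \emph{the entries of $\kappa^+-\kappa^-$ generate $J$.} If not, Nakayama's lemma gives an ideal $J'\subset J$ containing them, with $J/J'=k\epsilon$ one-dimensional. Consider the obstruction to lifting the universal local system to $R'=\Lambda[[y]]/J'$. Its restrictions to $(Y^\pm,T)$ are represented by the cocycles $\kappa^\pm/\epsilon$, which are equal. So it vanishes by \eqref{MV}, and a lift exists.

On the walls, this lift is given by $u^\pm+\epsilon\gamma^\pm$, for $1$--cochains $\gamma^\pm$ of $(Y,T)$ with $\kappa^\pm+\epsilon\,\delta\gamma^\pm=0$. Thus $\gamma^+-\gamma^-$ is a cocycle. There are no relative $0$--cochains, so by surjectivity in \eqref{MV} we can change the lift to make $\gamma^+=\gamma^-$. The $\Lambda$--algebra map $R\to R'$ classifying this lift sends $y$ to $y$. This forces $J\subset J'$, a contradiction, and the claim is proved.

We now form two Koszul complexes over $\Lambda$. The first, $\mathbf A$, is the tensor product of $\Lambda$ and the algebras $A\otimes A$ of all the walls. Its differential sends $\theta^\pm$ to $\kappa^\pm$, viewed as functions of the independent variables $u^\pm$. On the factor belonging to one wall this differential is
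\[
d+\sum_i\xi_{e^+,i}D_i^++\sum_i\xi_{e^-,i}D_i^-.
\]
The second complex is
\[
\mathbf B=\Lambda[y]/(y_j^3)\otimes\textstyle\bigwedge(\eta_1,\dots,\eta_m),\qquad d\eta=\kappa^+-\kappa^-.
\]
By the claim, $\kappa^+=\mathsf M(\kappa^+-\kappa^-)$ for some matrix $\mathsf M$. Define a map of differential graded $\Lambda$--algebras $\Phi\colon\mathbf A\to\mathbf B$ by sending $u^\pm$ to the series chosen above, and by
\[
\theta^+\mapsto\mathsf M\eta,\qquad\theta^-\mapsto\mathsf M\eta-\eta.
\]
It is well defined because every element of the maximal ideal of $\Lambda[y]/(y_j^3)$ has cube zero. Let $\Phi_0$ be its reduction modulo the maximal ideal of $\Lambda$. Taking the product over all walls, we have
\begin{equation}\label{nonzero}
\Phi_0\Bigl(\prod\Delta\Bigr)=\pm\prod_jy_j^2\cdot\eta_1\cdots\eta_m\ne0.
\end{equation}

Choose one end at each gluing, that is, a sign $\sigma$ for each wall. Suppose that the chosen ends and the marked ends together contain a clause in some copy of $E$. We show that
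\begin{equation}\label{zero}
\Phi_0\Bigl(\prod\zeta_1^{\sigma}\Bigr)=0,
\end{equation}
where the cycles are those of Lemma \ref{wall}. Use coefficients in the dual module $\Lambda^*=\bigotimes\Lambda_h^*$. The factor $\Lambda_h^*$ has a basis $1_h^*,\xi_{h,i}^*$, with $\xi_{h,j}\,\xi_{h,i}^*=\delta_{ij}1_h^*$ and $\xi_{h,j}1_h^*=0$. For a wall with chosen end $h$, pick $\zeta_0$ of the same degree as the $\zeta_i^\sigma$, with $d\zeta_0=-\sum D_i^\sigma\zeta_i^\sigma$. Then
\[
\Bigl(\zeta_0\otimes1_h^*+\sum_i\zeta_i^\sigma\otimes\xi_{h,i}^*\Bigr)\otimes1_{\bar h}^*
\]
is a cycle for the deformed differential. The product of these elements over all walls, and of $\xi_{h,1}^*$ over the marked ends, is a cycle $\omega\in\mathbf A\otimes_\Lambda\Lambda^*$ of degree $m$. If $\Xi$ is the product of the $\xi_{h,1}$ over all chosen and marked ends, then
\[
\Xi\,\omega=\prod\zeta_1^\sigma\otimes1^*.
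\]
Now $\Phi(\omega)$ is a cycle of top degree in $\mathbf B\otimes_\Lambda\Lambda^*$. This says exactly that it is annihilated by the entries of $\kappa^+-\kappa^-$, and hence by $J$. By our assumption, $\Xi$ is a multiple of one of the products in \eqref{word}, so it lies in $J$. Thus $\Phi_0(\prod\zeta_1^\sigma)\otimes1^*=0$. Since $\mathbf B$ is free over $\Lambda$, this proves \eqref{zero}.

If the lemma were false, \eqref{zero} would hold for every choice of signs. The sum of the cycles $\prod\zeta_1^\sigma$ over all choices is homologous to $\prod\Delta$. As $\mathbf B$ vanishes in degree $m+1$, we would get $\Phi_0(\prod\Delta)=0$, contradicting \eqref{nonzero}.
\end{proof}

We return to the manifolds $C_s$. For a set of ends $s$, write $s^\pm$ for the set of its elements of the form $e^\pm$ with $e\ne t$.

\begin{lemma}[Chains]\label{chains}
Suppose that $C_s$ and $C_{s'}$ are homeomorphic rel boundary. Then there is a sequence $s_0,\dots,s_n$, each term a choice of one end of every edge other than $t$, such that $s_0$ agrees with $s$, the term $s_n$ agrees with $s'$, and none of the sets $s_{j-1}^-\cup s_j^+$ contains a member of $\F$.
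\end{lemma}

\begin{proof}
Map $F$ onto $\mathbb Z$ by sending $x_e$ to $1$ for $e\ne t$, and the other generators to $0$. The corresponding cover $\widetilde C_s$ is a chain of copies of $N_s$, indexed by $\mathbb Z$. The edge $t$ is glued within each copy. For $e\neq t$, the solid torus $V_{e^+}$ of copy $j$ is glued to $V_{e^-}$ of copy $j+1$.

A homeomorphism $C_{s'}\to C_s$ rel boundary induces the identity on $F$. So it lifts to a homeomorphism of the covers which is the identity on the boundary and commutes with the deck translations. Let $C_-$ be the union of the copies with index $\le0$ in $\widetilde C_s$. Let $C_+$ be the image of the union of the copies with index $>n$ in $\widetilde C_{s'}$. For large $n$ these sets are disjoint, and the closure $K$ of their complement is a compact connected $4$--manifold.

The boundary of $K$ is a network made of copies $E_1,\dots,E_n$ of $E$. The tori $T_{e^-}$ of $E_1$ are filled as in $N_s$, and the tori $T_{e^+}$ of $E_n$ are filled as in $N_{s'}$, for $e\neq t$. So the marked ends are $s^-$ in $E_1$ and $(s')^+$ in $E_n$.

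The system $\rho$ is defined on all of $\widetilde C_s$. This space is homotopy equivalent to a graph, and it is the union of $C_-$, $K$ and $C_+$ along solid tori. The Mayer--Vietoris sequence gives $H_2(K;\g)=H_3(K;\g)=0$.

To find the walls, lift $q_s$ to a map from $\widetilde C_s$ to the cyclic cover of $\Gamma$, and restrict it to $K$. It is constant on each solid torus of $K\cap C_-$, and on the boundary of each solid torus of $K\cap C_+$. The target is aspherical, so after a homotopy it is constant on the latter solid tori as well. Now each gluing torus is the full preimage in $\partial K$ of the midpoint of an edge. Make the map transverse to these midpoints rel boundary \cite[Section 9.5]{FQ}, and take the components of their preimages which contain the tori. These are walls, and $\rho$ is trivial on them since it is pulled back from the graph.

Apply Lemma \ref{marking}, and let $s_j$, for $0<j<n$, record the ends marked at the gluings between $E_j$ and $E_{j+1}$. The marked ends in $E_j$ are $s_{j-1}^-\cup s_j^+$ together with one end of $t$. This set is admissible, so $s_{j-1}^-\cup s_j^+$ contains no member of $\F$.
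\end{proof}

Take the example with one edge $e$ besides $t$, and $\F=\{\{e^+,e^-\}\}$. Let $s=\{e^-,t^+\}$ and $s'=\{e^+,t^+\}$. In any sequence from $s$ to $s'$ there is a step from $e^-$ to $e^+$, and at that step $s_{j-1}^-\cup s_j^+=\{e^+,e^-\}$. So $C_s$ and $C_{s'}$ are $s$--cobordant but not homeomorphic rel boundary. It remains to change the group and to dispose of the boundary condition.

\begin{lemma}[Changing the group]\label{group}
Let $\pi$ be a finitely presented group mapping onto $F_2$. There is a compact smooth orientable $4$--manifold $B$ with $\pi_1B=\pi$, and a $3$--dimensional handlebody $H$ embedded in both $\Sigma$ and $\partial B$, such that the manifolds $M_s=B\cup_HC_s$ have the following properties. They are homotopy equivalent to $B$, they have connected boundary, and they are smoothly $s$--cobordant to one another. If $M_s$ and $M_{s'}$ are homeomorphic rel boundary, then so are $C_s$ and $C_{s'}$. If $\pi$ is free, $B$ can be taken to be a $1$--handlebody.
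\end{lemma}

\begin{proof}
Present $\pi$ by two generators mapping to a basis of $F_2$, and further generators $\delta_j$ in the kernel. Each relator is then a product of conjugates of the $\delta_j^{\pm1}$. Draw an unlink of dotted circles for the generators. Represent each relator by a zero-framed curve, obtained by banding a small unknot to meridians of the circles $\delta_j$. This diagram defines $B$. If $\pi$ is free, use a basis and no relators.

Attaching $2$--handles to meridians of the $\delta_j$ erases these circles. The relator curves then become a split unlink, which can be cancelled by $3$--handles. Hence $B$ embeds in $\#^2S^1\times S^3$, inducing the given surjection. Let $Z\cong\#^rS^1\times S^3$ be a connected cover of degree $r-1$, and let $\widehat B\subset Z$ be the preimage of $B$. Since $B$ has no $3$--handles, $\partial\widehat B$ is connected and maps onto $\pi_1Z$.

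Choose a wedge of $r$ circles in $\partial\widehat B$ representing a basis of $\pi_1Z$, in general position so that it projects to an embedded wedge in $\partial B$. Identify its regular neighborhood $H$ with that of a wedge of circles in $\Sigma$ representing a basis of $F$. The inclusion $H\to C_s$ is a homotopy equivalence, so $M_s\simeq B$. The $s$--cobordisms of Lemma \ref{fillings} extend by the product over $B$.

We need one observation. Suppose that $H$ is smoothly embedded in $\#^rS^1\times S^3$, inducing an isomorphism on $\pi_1$. Homotopic embedded graphs in a $4$--manifold are isotopic, and automorphisms of the free group are realized by handle slides. So the result of cutting open along $H$ is a $1$--handlebody. By \cite{LP} it is diffeomorphic rel boundary to a collar $H\times[0,1]$, pinched along $\partial H$.

Now let $M_s\to M_{s'}$ be a homeomorphism rel boundary. Loops in $\partial B$ can be pushed off $H$, so $\pi_1\partial M_s$ maps onto $\pi$. The homeomorphism therefore lifts, rel boundary, to the covers corresponding to $\widehat B$. These covers have the form
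\[
\widehat B\cup_HC_s\cup_{H'}C'_s\qquad\text{and}\qquad\widehat B\cup_HC_{s'}\cup_{H'}C'_{s'},
\]
where $H'$ is the rest of the preimage of $H$, and $C'_s,C'_{s'}$ are the corresponding finite covers of $C_s,C_{s'}$.

To both manifolds glue $-C'_s$, along the part of its boundary outside $H'$. By Lemma \ref{fillings}(c) and the observation, this turns each of $C'_s$ and $C'_{s'}$ into a collar on $H'$. So $\widehat B\cup_HC_s$ and $\widehat B\cup_HC_{s'}$ are homeomorphic rel boundary. Next glue to both the closure of $Z\smallsetminus\widehat B$, along the part of $\partial\widehat B$ outside $H$. This turns $\widehat B$ into $Z$ cut open along $H$, which is again a collar. So $C_s$ and $C_{s'}$ are homeomorphic rel boundary.
\end{proof}

Finally we use a construction of Akbulut and Ruberman \cite[Section 2]{AR}. For any closed connected oriented $3$--manifold, in our case $\partial M_s$, it provides a smooth cobordism $U$ to another $3$--manifold $\Sigma^*$ with three properties:
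\begin{itemize}
\item the inclusion $\partial M_s\to U$ is a homotopy equivalence;
\item there is a cobordism $U'$ with $U\cup_{\Sigma^*}U'\cong\partial M_s\times[0,1]$;
\item every diffeomorphism of $\Sigma^*$ extends over $U$, by the identity on $\partial M_s$.
\end{itemize}
The last property holds for homeomorphisms too, since in dimension three they are isotopic to diffeomorphisms.

The manifolds $M_s\cup U$ are smoothly $s$--cobordant and homotopy equivalent to $B$. Given any homeomorphism $M_s\cup U\to M_{s'}\cup U$, the third property lets us correct it to be the identity on $\Sigma^*$. Gluing on $U'$ then shows that $M_s$ and $M_{s'}$ are homeomorphic rel boundary. By Lemma \ref{group}, the same is true of $C_s$ and $C_{s'}$. We have seen that this is false for the two states of our example, and Theorem \ref{main} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boolean}]
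We may assume that each disjunction in $\varphi$ is nonempty and does not contain a variable together with its negation. Take an edge $e_{i\varepsilon}$ for each variable $i$ and each value $\varepsilon\in\{0,1\}$. Let $\F$ consist of the following sets:
\begin{enumerate}
\item[(i)] $\{e_{i0}^+,e_{i1}^+\}$, for each variable $i$;
\item[(ii)] for each disjunction, the set of all $e_{i\varepsilon}^-$ such that giving variable $i$ the value $\varepsilon$ falsifies one of its literals;
\item[(iii)] the four ends of any two distinct edges $e_{i\varepsilon}$.
\end{enumerate}
A choice $s$ of one end of each edge defines sets $Q_i(s)=\{\varepsilon: e_{i\varepsilon}^-\in s\}$. Their product $Q(s)$ is a face of the cube of assignments, possibly empty. It is nonempty exactly when $s^+$ contains no set of type (i). In that case, it consists of satisfying assignments exactly when $s^-$ contains no set of type (ii). So the states containing $t^+$ correspond to the nonempty faces on which $\varphi$ is true.

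For a satisfying assignment $\alpha$, let $s$ be the state with $Q(s)=\{\alpha\}$, and put $M_\alpha=M_s\cup U$. Part (a), and the statements about the fundamental group and the homotopy type, were established above.

For (b), let $\alpha$ and $\alpha'$ be satisfying assignments which differ in one variable. Let $s$ be the state of $\alpha$, and $s''$ the state of the face $\{\alpha,\alpha'\}$. They differ on one edge. Apart from $t^+$, their union is $s^+\cup(s'')^-$, and only one edge contributes both of its ends. So the union is admissible, and Lemma \ref{fillings}(b) applies. It applies in the same way to $s''$ and the state of $\alpha'$.

For (c), suppose that $M_\alpha$ and $M_{\alpha'}$ are homeomorphic. As in the proof of Theorem \ref{main}, the corresponding manifolds $C_s$ and $C_{s'}$ are homeomorphic rel boundary. Take the sequence $s_0,\dots,s_n$ of Lemma \ref{chains}. By (i) and (ii), each $Q(s_j)$ is a nonempty face of satisfying assignments. By (iii), at most one edge has $e^-\in s_{j-1}$ and $e^+\in s_j$. Hence $Q_i(s_{j-1})\subset Q_i(s_j)$ for all but at most one $i$. Consecutive faces therefore contain assignments which differ in at most one variable, and $\alpha$ is connected to $\alpha'$.
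\end{proof}

\begin{proof}[Proof of Corollary \ref{pspace}]
For formulas with at most three literals in each disjunction, it is PSPACE--complete to decide whether two satisfying assignments are connected \cite{GKMP}. Apply the preceding proof with $\pi=F_2$, without attaching $U$. It shows that two assignments are connected if and only if the corresponding manifolds $M_s\simeq S^1\vee S^1$ are homeomorphic rel boundary.

It remains to draw the diagrams. Plumb the handles for all edges, as in the proof of Lemma \ref{fillings}(c). The Kirby diagram of the result consists of $L$, with dots on the plain components, and with a clasp and a dotted circle added for each edge. Surgery on the spheres $S_h$ puts dots on the components in $s$ and gives $C_s$. Gluing to $B$ along $H$ adds two dotted circles and $r$ two-handles, independently of $s$. If the cover $Z$ is taken cyclic, these handles follow words of length $O(r)$. The words $w_c$ have bounded length, and their number is polynomial in the size of $\varphi$. So the diagrams can be drawn in polynomial time.
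\end{proof}

\end{document}
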